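\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hel}{\mathcal H}
\newcommand{\Tube}{\mathcal T}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\title[The sharp condition for prescribed curvature blowup]{Minimal laminations with prescribed curvature blowup: the sharp condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the small functions $\lambda$ that occur as the scale of the helicoidal core of a minimal disk embedded in a tube of fixed radius about a $C^{1,1}$ curve. The characterization is exact up to a factor tending to one. Up to bounded factors, it says that $\lambda\log(1/\lambda)$ is Lipschitz. We deduce that the slowest curvature blowup for limits of embedded minimal disks is $|A|\sim\frac{2\sqrt2}{\pi}r^{-1}\log(1/r)$. We also show that every compact subset of a $C^{1,1}$ arc is a blowup set, and that a blowup set need not lie on a $C^{1,1}$ curve. The last result answers a question of White.
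\end{abstract}

\maketitle

\section{Introduction}

In this article we decide how the scale of a helicoid may vary along a curve, if the surface is to remain minimal and embedded out to a fixed distance.

Let $\Hel=\{(\rho\cos\theta,\rho\sin\theta,\theta):\rho,\theta\in\R\}$ be the helicoid, on which $|A|=\sqrt2/(1+\rho^2)$. A \emph{curve} is a properly embedded, unit speed, $C^{1,1}$ map $\gamma(\sigma):\R\to\R^3$. It has \emph{reach at least $R$} if its open normal disks of radius $R$ are disjoint; then $|\ddot\gamma|\le1/R$. We write $D_\sigma$ for the open unit normal disk at $\gamma(\sigma)$, and $\Tube_\gamma=\bigcup_\sigma D_\sigma$ for the unit tube.

\begin{definition}
Let $\lambda:\R\to(0,\infty)$ be continuous. A surface $\Sigma$ is \emph{$\epsilon$-modeled on $(\gamma,\lambda)$} if for each $\sigma$, after a rotation taking $\dot\gamma(\sigma)$ to $e_z$, the surface $\lambda(\sigma)^{-1}(\Sigma-\gamma(\sigma))$ agrees in $B_{1/\epsilon}$ with a normal graph over $\Hel\cap B_{2/\epsilon}$ of $C^2$ norm at most $\epsilon$.

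A bounded continuous function $\mu:\R\to(0,\infty)$ is \emph{admissible} if a solution of $\sigma'(t)=\mu(\sigma(t))$ extends holomorphically to the strip $|\im t|<1$, with $\re\sigma'>0$ there.
\end{definition}

By the Poisson representation on a strip, admissibility means that $\sigma'$ is the convolution of $\sech(\pi t/2)$ with a positive measure.

\begin{theorem}\label{Main}
For each $\epsilon>0$ there is $\delta>0$ so that the following hold whenever $\gamma$ has reach at least $1/\delta$ and $\lambda\le\delta$.
\begin{enumerate}
\item If $\lambda\log(1/\lambda)$ is within a factor $1+\delta$ of an admissible function, then there is a minimal disk, properly embedded in $\Tube_\gamma$, which is $\epsilon$-modeled on $(\gamma,\lambda)$. It satisfies $|A|\dist(\cdot,\gamma)\le C$ for an absolute constant $C$.
\item Conversely, if some minimal disk properly embedded in $\Tube_\gamma$ is $\delta$-modeled on $(\gamma,\lambda)$, then $\lambda\log(1/\lambda)$ is within a factor $1+\epsilon$ of an admissible function.
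\end{enumerate}
\end{theorem}

The condition can be tested with one derivative:

\begin{corollary}\label{Lip}
For each $\epsilon>0$ there is $\delta>0$ so that, for $\gamma$ and $\lambda$ as above:
\begin{enumerate}
\item If $\lambda$ is Lipschitz and $|\dot\lambda|\log(1/\lambda)\le\delta$, then the conclusion of Theorem \ref{Main}(1) holds.
\item Under the hypothesis of Theorem \ref{Main}(2), $\lambda\log(1/\lambda)$ is within a factor $1+\epsilon$ of a $\frac\pi2$-Lipschitz function. The constant $\frac\pi2$ is optimal.
\end{enumerate}
\end{corollary}

The closest earlier result is the main theorem of Kleene \cite{K2}. It gives existence when $\gamma$ is a line segment, $\lambda$ is small, and
\[
|\dot\lambda|,\quad|\lambda\ddot\lambda|,\quad|\lambda^2\dddot\lambda|\ \le\ C_1\lambda^{a}\qquad\text{for some }a>0.
\]
Corollary \ref{Lip}(1) replaces the power by a logarithm, removes the conditions on higher derivatives, and allows a curved axis. Theorem \ref{Main} goes on to settle, for the helicoid, the question of Breiner and Kleene \cite{BK2} about the restrictions on a scale function. In \cite{K2} the comparison with $\Hel$ is phrased on balls of radius comparable to $1/\lambda$, in an unspecified norm. Unweighted closeness on such balls is impossible in general when $\lambda$ varies, so we use balls of radius $1/\epsilon$. On the whole tube, our disk is the image of part of a helicoid under an explicit diffeomorphism.

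Recall that a sequence of properly embedded minimal disks subconverges to a minimal lamination $\mathcal L$ away from its curvature blowup set $K$. We can prescribe both the set and the rate:

\begin{corollary}\label{Sets}
There is $R$ so that, if $\gamma$ has reach at least $R$ and $m:\R\to[0,\frac12]$ is Lipschitz, then some sequence of minimal disks properly embedded in $\Tube_\gamma$ has $K=\gamma(m^{-1}(0))$ and
\[
C^{-1}\frac{\log(1/m(\sigma))}{m(\sigma)}\le\sup_{\mathcal L\cap D_\sigma}|A|\le C\,\frac{\log(1/m(\sigma))}{m(\sigma)}\qquad\text{whenever }m(\sigma)>0.
\]
Here $C$ depends only on the Lipschitz constant of $m$.
\end{corollary}

After a dilation, every compact subset of a $C^{1,1}$ arc is therefore a blowup set. This was known for subsets of a line by Hoffman--White \cite{HW} and Kleene \cite{K1}, following \cite{CM4,D,Kh}, and for whole $C^{1,1}$ curves by Meeks--Weber \cite{MW}. At distance $h$ from $K$ we obtain the rates $|A|^2\asymp h^{-2(1+a)}$ of \cite{K2}, and also the slower rate $h^{-2}\log^2(1/h)$. Nothing slower occurs, for any embedded disks:

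\begin{theorem}\label{Lower}
For each $\epsilon>0$ there is $\delta>0$ with the following property. Let $\Sigma$ be a compact embedded minimal disk with $0\in\Sigma$, $\partial\Sigma\subset\partial B_1$ and $|A|(0)=\sqrt2/\lambda_0$. If $\lambda_0\le r\le\delta$, then
\[
\max_{\Sigma\cap\partial B_r}|A|\ge(1-\epsilon)\sqrt2\,\frac{\log(1/m)}{m},\qquad\text{where }m=\lambda_0\log(1/\lambda_0)+\frac\pi2r.
\]
\end{theorem}

\begin{corollary}\label{Slowest}
Let $(\mathcal L,K)$ be a limit of minimal disks properly embedded in an open subset of $\R^3$, with $0\in K$. As $r\to0$ through radii with $K\cap\partial B_r=\emptyset$,
\[
\max_{\mathcal L\cap\partial B_r}|A|\ge\Big(\frac{2\sqrt2}{\pi}-o(1)\Big)\frac{\log(1/r)}{r}.
\]
The constant is optimal, even when $0$ is isolated in $K$.
\end{corollary}

Meeks, P\'erez and Ros \cite{MPR} proved that a minimal lamination of a punctured ball extends across the puncture if $r|A|$ is bounded. Corollary \ref{Slowest} gives the exact threshold for limits of disks; we make no claim about other laminations. The examples of \cite{BK1}, in which $r|A|$ is bounded, are embedded only in a cone.

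White \cite{W} proved that $K$ lies locally in the graph of a $C^1$ function, and asked whether $C^1$ can be replaced by $C^{1,1}$. It can when $K$ is a curve, by Meeks \cite{M}. In general it cannot:

\begin{theorem}\label{NotC11}
There is a sequence of minimal disks properly embedded in a ball whose blowup set $K$ contains a point $p$ with the following property. No neighborhood of $p$ in $K$ lies, after any rotation, in the graph of a $C^{1,1}$ function $\R\to\R^2$.
\end{theorem}

Our construction uses Bj\"orling's formula with a spinning normal, as in \cite{MW}; for a line it reduces to Weierstrass data of the type used in \cite{CM4}. We prove embeddedness by showing that the surfaces obtained by varying the phase of the normal sweep out the tube. This parallels the use of rotated copies in \cite{HW}. The converse rests on the work of Colding--Minicozzi \cite{CM2,CM3}, Meeks--Rosenberg \cite{MR} and Meeks \cite{M}. The use of the Harnack inequality for the separation between sheets is due to Colding and Minicozzi, and Lemma \ref{Asymptotic} is a relative of their expansions in \cite{CM1}. We also use the entropy differential of Bernstein and Mettler \cite{BM}. Bernstein and Breiner showed that an embedded disk is close to a helicoid on the scale of its curvature \cite{BB1}, and that it may be distorted on larger scales \cite{BB2}.

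\section{Preliminaries}

\subsection{Notation}
Constants $C$ may change from line to line, and subscripts indicate dependence on parameters. The dot product on $\C^3$ is complex bilinear. We set
\[
U_b=\{\xi\in\C:|\im\xi|\le b\},\qquad G_\eta(\xi)=\frac{e^{-\xi^2/\eta^2}}{\eta\sqrt\pi},\qquad (G_\eta*u)(\xi)=\int_\R G_\eta(\xi-t)u(t)\,dt.
\]
If $u$ grows at most exponentially on $\R$, then $G_\eta*u$ is entire.

\subsection{Functions with positive real part}
Let $\mathcal P$ be the set of holomorphic functions $\Lambda$ on $|\im\xi|<1$ which are real on $\R$ and satisfy $\re\Lambda>0$.

\begin{lemma}\label{PLemma}
Let $\Lambda\in\mathcal P$, $b<1$ and $0<\eta\le1$. Then $|\arg\Lambda|\le\frac\pi2|\im\xi|$, and $|\Lambda'/\Lambda|\le\frac\pi2$ on $\R$. On $U_b$ we have
\[
|\Lambda'/\Lambda|\le C_b,\qquad|G_\eta*\Lambda-\Lambda|\le C_b\,\eta\,|\Lambda|.
\]
In particular, admissible functions are $\frac\pi2$-Lipschitz.
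\end{lemma}

\begin{proof}
The harmonic function $\arg\Lambda$ is bounded by $\pi/2$ and vanishes on $\R$. The maximum principle on each half of the strip gives the first bound. The Cauchy--Riemann equations and the interior gradient estimate then give the bounds on $\Lambda'/\Lambda$. Shifting the contour gives $(G_\eta*\Lambda)(\xi)=\int_\R G_\eta(t)\Lambda(\xi-t)\,dt$, and $|\Lambda(\xi-t)/\Lambda(\xi)-1|\le e^{C_b|t|}-1$. This proves the last estimate. Finally, $\dot\mu=\sigma''/\sigma'$.
\end{proof}

Approximate admissibility is a local condition:

\begin{lemma}\label{Local}
Let $\mu_n:\R\to(0,\infty)$ be bounded and continuous, and let $\sigma_n'=\mu_n(\sigma_n)$. Suppose that for all choices of $t_n$, every subsequence of $\sigma_n'(t_n+\cdot)/\sigma_n'(t_n)$ subconverges locally uniformly on $\R$ to an element of $\mathcal P$. Then there are admissible $\tilde\mu_n$ with $\tilde\mu_n/\mu_n\to1$ uniformly.
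\end{lemma}

\begin{proof}
By Lemma \ref{PLemma}, for large $n$ the function $\log\sigma_n'$ oscillates by at most $2$ on every unit interval. Hence $|\log(\sigma_n'(t+u)/\sigma_n'(t))|\le2+2|u|$. Fix $b<1$, and then $\eta$ small in terms of $b$. Dominated convergence and Lemma \ref{PLemma} show that, for large $n$, we have $\re(G_\eta*\sigma_n')>0$ on $U_b$ and $G_\eta*\sigma_n'=(1+O(\eta))\sigma_n'$ on $\R$. Also $G_\eta*\sigma_n-\sigma_n=O(\eta)\sigma_n'$ on $\R$, so $(G_\eta*\sigma_n)(t)=\sigma_n(t+O(\eta))$.

Thus $\xi\mapsto(G_\eta*\sigma_n)(b\xi)$ defines an admissible function $\tilde\mu_n$, and $\tilde\mu_n/\mu_n=b+O(\eta)$ for large $n$. Let $b\to1$ and $\eta\to0$ along a diagonal sequence.
\end{proof}

\subsection{Embedded minimal disks}
By the convex hull property, each component of the intersection of a properly embedded minimal disk with an interior ball is a disk. We use two known results.

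\begin{known}\label{Compact}
Let $M_n$ be minimal disks properly embedded in open balls which exhaust $\R^3$. Suppose that $\sup|A|$ over some fixed ball has a positive lower bound. Then one of the following holds for a subsequence.
\begin{enumerate}
\item[(i)] $M_n$ converges smoothly, with multiplicity one, to a helicoid.
\item[(ii)] The curvature blows up at every point of a line $\ell$, and away from $\ell$ the $M_n$ converge smoothly to the foliation by planes perpendicular to $\ell$.
\end{enumerate}
\end{known}

Case (ii) is \cite[Theorem 0.1]{CM3} together with \cite{M}, in the form recorded in \cite{W}. Case (i) occurs when the curvature is locally bounded. It comes from \cite{CM3} and \cite{MR}; see \cite{BB1}.

\begin{known}[{\cite[Theorem 0.2]{CM2}}]\label{Extend}
Given $N\in\mathbb N$ and $\epsilon>0$, there are $C_1,C_2$ with the following property. Let $0\in\Sigma\subset B_R$ be an embedded minimal disk with $\partial\Sigma\subset\partial B_R$, and suppose $\max_{\Sigma\cap B_{r}}|A|\ge2C_1/r$ for some $r<R$. Then, after a rotation, $\Sigma$ contains an $N$-valued graph over the annulus $2r<\sqrt{x^2+y^2}<R/C_2$ which has gradient at most $\epsilon$ and lies in $\{z^2\le\epsilon^2(x^2+y^2)\}$.
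\end{known}

\section{Outline}

A unit tube cuts from the helicoid $\lambda\Hel$ a conformal strip of half-width about $L=\log(1/\lambda)$. For a general embedded disk, the separation between successive turns is positive and nearly harmonic on such a strip, and it is close to $2\pi\lambda$ near the axis. Measuring the turning angle in units of $L$ gives the parameter $t$, with $d\sigma/dt=\lambda\log(1/\lambda)$. This explains the definition of admissibility. The two propositions below make the argument precise in each direction.

For the construction, let $S:\R\to(0,\infty)$ be continuous, and set
\[
I_\theta=\{\theta+is:|s|\le S(\theta)\},\qquad\Omega=\bigcup_\theta I_\theta.
\]
Let $f$ and $k$ be holomorphic near $\Omega$, with $f$ real on $\R$ and $\re f>0$. Write $k=k_1+ik_2$, where $k_1,k_2$ are holomorphic and real on $\R$. In the variable $\zeta=\theta+is$, solve
\begin{equation}\label{Frame}
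c'=fT,\qquad T'=k_1n_1+k_2n_2,\qquad n_j'=-k_jT,
\end{equation}
with $c(0)\in\R^3$ and $(n_1,n_2,T)(0)$ a positive orthonormal basis of $\R^3$. The frame stays orthonormal for the bilinear product. So Bj\"orling's formula
\begin{equation}\label{Bjorling}
X(\zeta)=c(0)+\re\int_0^\zeta f\,\big(T-i\cos\zeta\,n_1-i\sin\zeta\,n_2\big)\,d\zeta
\end{equation}
defines a conformal minimal immersion with $X=c$ on $\R$.

\begin{proposition}\label{Embed}
There are absolute constants $\epsilon_0,C>0$ with the following property. Let $\gamma$ have reach at least $10$, and suppose that:
\begin{enumerate}
\item[(a)] $|f|\le\epsilon_0$, $|f'|\le\epsilon_0\re f$ and $|k|\,(|f|e^s)^{1/2}\le\epsilon_0\re f$ on $\Omega$;
\item[(b)] $\int_{I_\theta}(|f|+|k|)\,ds\le\epsilon_0\min_{I_\theta}(\re f/|f|)$ for each $\theta$;
\item[(c)] $|f|\sinh s=2$ when $s=S(\theta)$;
\item[(d)] $c|_\R$ is proper, and for each $\theta$ there is $\sigma$ with $|c(\theta)-\gamma(\sigma)|+|T(\theta)-\dot\gamma(\sigma)|\le\epsilon_0$.
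\end{enumerate}
Then $\Sigma=X(\Omega)\cap\Tube_\gamma$ is a minimal disk properly embedded in $\Tube_\gamma$, and
\begin{equation}\label{CurvBound}
|A|(X(\zeta))\,\big(f(\theta)+|X(\zeta)-c(\theta)|\big)\le C.
\end{equation}
Suppose further that, for a sequence of such data and real points $\theta_n$, we have $f_n(\theta_n)\to0$, and $f_n(\theta_n+\cdot)/f_n(\theta_n)\to1$ and $k_n(\theta_n+\cdot)\to0$ locally uniformly on $\C$. Then, after rotations taking $T_n(\theta_n)$ to $e_z$, the surfaces $f_n(\theta_n)^{-1}(\Sigma_n-c_n(\theta_n))$ converge smoothly to $\Hel$ with multiplicity one.
\end{proposition}

For the converse, write points of $\R^3$ as $(W,z)\in\C\times\R$. A statement about a sequence holds \emph{near the origin} if it holds uniformly in $B_{r_n}$, for large $n$, whenever $r_n\to0$ slowly enough.

\begin{proposition}\label{Profile}
Let $\Sigma_n$ be compact embedded minimal disks with boundaries in spheres about $0$ of radii in $[\frac12,1]$. Suppose $|A|(x_n)\to\infty$ for some $x_n\in\Sigma_n$ with $x_n\to0$. After passing to a subsequence and applying an orthogonal map, the following hold near the origin.
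\begin{enumerate}
\item The set $\Gamma_n\subset\Sigma_n$ where the normal is horizontal is a graph $\{(a_n(z),z)\}$. Put $\lambda_n(z)=\sqrt2/|A|(a_n(z),z)$. Then $\dot a_n$, $\lambda_n$ and $\dot\lambda_n$ tend to $0$. The surfaces $\lambda_n(z)^{-1}(\Sigma_n-(a_n(z),z))$ converge to $\Hel$, up to rotations about its axis.
\item Let $\rho=|W-a_n(z)|$. At points of $\Sigma_n$ where $\rho/\lambda_n(z)\to\infty$, we have $\rho|A|\to0$ and the tangent planes become horizontal.
\item Let $z_n\to0$, $\mu_n=\lambda_n\log(1/\lambda_n)$ and $t=\int_{z_n}^zdz/\mu_n$. As a function of $t$, the ratio $\mu_n/\mu_n(z_n)$ subconverges locally uniformly on $\R$ to an element of $\mathcal P$.
\end{enumerate}
\end{proposition}

Theorem \ref{Main}(1) follows by applying Proposition \ref{Embed} to a holomorphic smoothing of $\gamma$. Theorem \ref{Main}(2) and Theorem \ref{Lower} follow from Proposition \ref{Profile}. Theorem \ref{NotC11} exploits the asymmetry of (a), which makes $k$ small relative to $\re f$ only near the upper edge of $\Omega$.

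\section{Proof of Proposition \ref{Embed}}

All implied constants in this section are absolute.

\subsection{A family of surfaces}
Put $N=n_1+in_2$ and $\tilde N=n_1-in_2$. Then $N'=-kT$ and $\overline{\tilde N(\zeta)}=N(\bar\zeta)$. For $\varphi\in\R$, define
\[
\Psi(\theta,s,\varphi)=\re\big[c(\theta+is)+e^{-i\varphi}V\big],\qquad V=\frac12\int_{-s}^se^\tau(fN)(\theta+i\tau)\,d\tau.
\]
Here $\re c$ is even in $s$ and $V$ is odd. So $\Psi$ is a smooth function of $\theta$ and $y=se^{i\varphi}\in\C$, and we may assume $s\ge0$. Differentiation gives
\begin{equation}\label{PsiS}
\partial_s\Psi=\re\big[if(T-i\ee)\big],\qquad\ee=\tfrac12\big(e^{s-i\varphi}N+e^{-s+i\varphi}\tilde N\big),
\end{equation}
where $f$ and the frame are evaluated at $\zeta$. Note that $\ee=\cos(\varphi+is)n_1+\sin(\varphi+is)n_2$. Hence, for each constant $\alpha$, the map $X_\alpha(\zeta)=\Psi(\theta,s,\theta+\alpha)$ is the immersion \eqref{Bjorling} with $\cos(\zeta+\alpha)$ and $\sin(\zeta+\alpha)$ in place of $\cos\zeta$ and $\sin\zeta$. In particular $X_0=X$.

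\subsection{The map $\Psi$ is a local diffeomorphism}
This is clear at $y=0$. For $s>0$, let $\nu$ be the unit normal of the surface $X_\alpha$ through the given point. It suffices to show that $\nu\cdot\partial_\varphi\Psi\ne0$.

By (a), the functions $\log|f|$ and $\log\re f$ are $\epsilon_0$-Lipschitz on $I_\theta$. So $|f|\sinh s$ increases with $s$, and (a) and (c) give $|f|e^{|s|}\le5$ on $\Omega$. Let $q=\min_{I_\theta}(\re f/|f|)$. By (b), the frame along $I_\theta$ is within $O(\epsilon_0q)$ of its real value at $\theta$.

The normal is determined smoothly by the null vector $(T-i\ee)/\cosh s$, whose length is close to $\sqrt2$. Comparison with the helicoid gives, for a choice of sign,
\[
\nu=\tanh s\,T(\theta)+\sech s\,\big(\sin\varphi\,n_1(\theta)-\cos\varphi\,n_2(\theta)\big)+O(\epsilon_0q).
\]
Thus $\nu\cdot T=\tanh s+O(\epsilon_0q)$ and $\nu\cdot\tilde N=ie^{-i\varphi}\sech s+O(\epsilon_0q)$ at $\zeta$. We need a finer estimate for $\nu\cdot N$, and we get it from the exact relation $\nu\cdot(T-i\ee)=0$:
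\[
e^{s-i\varphi}\,\nu\cdot N=-2i\,\nu\cdot T-e^{-s+i\varphi}\,\nu\cdot\tilde N=-ie^s\sech s+O(\epsilon_0q).
\]
Therefore
\begin{equation}\label{NuN}
e^{-i\varphi}\,\nu\cdot N(\zeta)=\sech s\,\big(-i+O(\epsilon_0q)\big).
\end{equation}

Next write $V=(f(\zeta)\sinh s+E_1)N(\zeta)+E_2$, where
\begin{align*}
E_1&=\frac12\int_{-s}^se^\tau\big(f(\theta+i\tau)-f(\zeta)\big)\,d\tau,\\
E_2&=\frac12\int_{-s}^se^\tau f(\theta+i\tau)\big(N(\theta+i\tau)-N(\zeta)\big)\,d\tau.
\end{align*}
By (a), $|f(\theta+i\tau)-f(\zeta)|\le(e^{\epsilon_0(s-\tau)}-1)\re f(\zeta)$. Hence $|E_1|\le C\epsilon_0\sinh s\,\re f(\zeta)$. Using $N'=-kT$, Fubini's theorem and (a), we also get
\[
|E_2|\le C\int_{-s}^s|k|\,|f|e^\tau\,d\tau\le C\epsilon_0\int_{-s}^s(|f|e^\tau)^{1/2}\re f\,d\tau\le C\epsilon_0\tanh s\,\re f(\zeta).
\]
The last step holds because $(|f|e^\tau)^{1/2}\re f\le Ce^{(\tau-s)/4}\re f(\zeta)$. Since $q|f|\le\re f$, these bounds and \eqref{NuN} give
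\[
\nu\cdot\partial_\varphi\Psi=\im\big[e^{-i\varphi}\,\nu\cdot V\big]=-(1+O(\epsilon_0))\tanh s\,\re f(\zeta)\ne0.
\]

\subsection{Embeddedness}
Let $Y=\sinh s\,\re[e^{-i\varphi}f(\zeta)N(\theta)]$. This vector is perpendicular to $T(\theta)$ and has length $|f|\sinh s\le2$. The estimates above, (b) and \eqref{PsiS} give
\[
\Psi=c(\theta)+Y+O(\epsilon_0),\qquad\partial_s\Psi=Y+O(\epsilon_0).
\]
By (d) and the bound on the reach, $\dist(\Psi,\gamma)=|Y|+O(\epsilon_0)$. Where this distance equals $1$, the gradient of $\dist(\cdot,\gamma)$ is $Y+O(\epsilon_0)$, and so $\partial_s\dist(\Psi,\gamma)>0$. By (c), the distance crosses the value $1$ exactly once on each ray. Hence
\[
\mathcal D=\Psi^{-1}(\Tube_\gamma)=\{(\theta,se^{i\varphi}):0\le s<s_*(\theta,\varphi)\}
\]
for a continuous positive function $s_*$.

Since $c|_\R$ is proper and $\Psi-c(\theta)$ is bounded, the local diffeomorphism $\Psi:\mathcal D\to\Tube_\gamma$ is proper. It is therefore a covering map. As $\mathcal D$ is connected and $\Tube_\gamma$ is simply connected, it is a diffeomorphism. The surface $\Sigma$ is the image of the helicoidal disk $\{(\theta,y)\in\mathcal D:y\in\R e^{i\theta}\}$, so it is a properly embedded disk.

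\subsection{The remaining claims}
Let $\Phi$ be the integrand in \eqref{Bjorling}. By (a), $|k|\le C$ on $\Omega$. Thus $|\Phi|$ is comparable to $|f|\cosh s$, and $|\Phi'|\le C|\Phi|$. It follows that $|A|\le C/(|f|\cosh s)$. Integration along $I_\theta$ gives $f(\theta)+|X(\zeta)-c(\theta)|\le C|f(\zeta)|\cosh s$. This proves \eqref{CurvBound}.

For a sequence as in the last claim, the translated, rotated and rescaled maps $\Psi_n$ converge smoothly on compact sets to $(\theta,se^{i\varphi})\mapsto(e^{i\varphi}\sinh s,\theta)$. This is a diffeomorphism of $\R^3$ which takes $\{y\in\R e^{i\theta}\}$ to $\Hel$. Since each $\Psi_n$ is injective on $\mathcal D_n$, the convergence has multiplicity one. \qed

\section{Proof of Proposition \ref{Profile}}

\subsection{The axis}
A \emph{blowup} is a subsequential limit of $r_n^{-1}(\Sigma_n-y_n)$ as in Theorem \ref{Compact}, where $y_n\to0$ and $r_n\to0$. Its \emph{direction} is that of the axis in case (i), and that of $\ell$ in case (ii).

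Let $y_n$ maximize $(|A|(x_n)^{-1/2}-|y-x_n|)|A|(y)$ on $\Sigma_n$. Rescaling by $|A|(y_n)$ gives locally bounded curvature, and hence a helicoidal blowup. Pass to the corresponding subsequence, and make this helicoid vertical and right-handed.

\emph{Every blowup is then vertical.} Suppose first that $(y_n,r_n)$ and $(y_n',r_n')$ define blowups along the same subsequence, with $r_n+|y_n-y_n'|=o(r_n')$. Apply Theorem \ref{Extend} at a point within $O(r_n)$ of $y_n$ where $|A|\ge1/(Cr_n)$. For each $\epsilon$ we obtain a multi-valued graph of gradient at most $\epsilon$, with inner radius $O(r_n)$ and outer radius bounded below. In both blowups this graph contains points arbitrarily far from the axis or singular line. At such points the normal is arbitrarily close to the direction of the blowup. So the two directions agree. An arbitrary blowup and the original one can both be compared in this way with a third blowup at a larger scale.

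The original helicoid shows that $\Gamma_n$ has points tending to $0$. Let $y_n\in\Gamma_n$ be any such points, and let $r_n$ be the least $r$ with $r\max_{\Sigma_n\cap\overline B_r(y_n)}|A|\ge1$. Then $r_n\to0$, and the curvature of the resulting blowup is bounded in the open unit ball. The normal at $y_n$ is horizontal, so case (ii) is impossible. The blowup is thus a vertical helicoid whose axis passes through $0$.

On such a helicoid the vertical component of the normal vanishes transversally along the axis, and $|A|$ is constant there. So near the origin $\Gamma_n$ is a union of almost vertical curves, along which $\lambda_n\to0$ and $\dot\lambda_n\to0$. Suppose two of its points had the same height. Their distance would be much larger than both of their scales. Rescaling by this distance would give a blowup with two singular points on a horizontal line, which is impossible. So $\Gamma_n$ is a single graph, and by continuity all the helicoids along it are right-handed. This proves (1).

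If $\rho/\lambda_n(z)\to\infty$, rescale by $\rho$ about $(a_n(z),z)$. The curvature blows up at the origin, so the limit is the horizontal foliation, with the $z$-axis as singular line. This proves (2).

\subsection{Coordinates on the sheets}
We turn to (3), and usually drop the index $n$. Set
\[
\lambda_0=\lambda(z_n),\qquad L=\log(1/\lambda_0),\qquad\theta=\int_{z_n}^z\frac{dz}{\lambda}.
\]
We write $\lambda(\theta)$ for $\lambda$ at the height with parameter $\theta$. Fix $M>1$. Since $d\log\lambda/d\theta=o(1)$, we have $\lambda=\lambda_0e^{o(L)}$ for $|\theta|\le ML$. In particular these points of $\Gamma$ tend to the origin.

Let $p=W-a(z)$, so that $\rho=|p|$. By (1) and (2), where $\rho\ge\lambda(z)$ the surface is locally a graph $z=u(W)$ with $|\nabla u|\le2$. There $dp=dW+o(|dW|)$, so $p$ is a local coordinate. The set $\{\rho=\lambda(z)\}\cap\Sigma$ consists of two curves. On each of them $p=\lambda(\theta)e^{i\varphi(\theta)}$, with $d\varphi/d\theta=1+o(1)$.

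From each point of these curves, lift the ray $s\mapsto\lambda(\theta)e^{s+i\varphi(\theta)}$, $s\ge0$, to $\Sigma$ by means of $p$. Along a lift $|dz|\le3\,d\rho$, so $\rho-\lambda(z)$ increases. The lifts are therefore disjoint, and they exist for $s\le bL$, for any fixed $b<1$. They form two \emph{sheets} with coordinates $(\theta,s)$, in which
\begin{equation}\label{Conf}
\frac{dW}{p}=ds+i\,d\theta+o(|ds|+|d\theta|).
\end{equation}
We orient each sheet by $W$. After passing to a subsequence, any sequence of points $x_n$ on a sheet is of one of two types.

\emph{Type I: $s$ is bounded.} The rescaled surface near $x_n$ converges to $\Hel$.

\emph{Type II: $s\to\infty$.} Then $\rho/\lambda(z)\to\infty$. Rescale by $\rho(x_n)$ about the point of $\Gamma$ at the height of $x_n$. By (2) and path lifting, the surface through $x_n$ becomes the graph of a function $u_n$. The domains of the $u_n$ exhaust the universal cover $\widetilde{\C^*}$ of $\C\setminus\{0\}$, and $u_n\to0$ smoothly on compact sets. We call this the \emph{rescaled picture}.

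Estimates proved for sequences of both types hold uniformly on the sheets.

\subsection{The separation}
Let $\mathbf v(\nabla u)=\nabla u/\sqrt{1+|\nabla u|^2}$, with components $\mathbf v_1,\mathbf v_2$, and write $W=x+iy$. By the minimal surface equation, the form
\[
\omega=du+i\,(\mathbf v_1\,dy-\mathbf v_2\,dx)
\]
is closed. Given a point $(W,z)$ of a sheet, lift to $\Sigma$ the counterclockwise circle through $W$ centered at $a(z)$. Let $F$ be the integral of $\omega$ over this lift. Then $w=\re F$ is the height gained in one turn.

\begin{lemma}\label{Separation}
We have $\re F>0$. At points of type I, $F/\lambda\to2\pi$ smoothly. At points $x_n$ of type II, $|F_{\overline W}|\le o(1)|F_W|$, and $(F-F(x_n))/w(x_n)\to0$ smoothly on compact sets in the rescaled picture. Consequently $|F|=\lambda_0e^{o(L)}$ on the sheets.
\end{lemma}

\begin{proof}
The type I statement follows from the convergence to $\Hel$. If $w$ vanishes at a point, then the lifted circle closes up. Since $\Sigma$ is embedded, $w$ then vanishes nearby. The sheet is connected and $w>0$ at $s=0$, so $w>0$ everywhere.

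At points of type II, subtract the values of $\omega$ on successive turns. This gives
\[
\nabla\im F=J\mathcal A\nabla w,\qquad\mathcal A=\int_0^1D\mathbf v(\nabla u+\tau\nabla w)\,d\tau,
\]
where $J$ is rotation by $\pi/2$. In the rescaled picture $\mathcal A$ tends smoothly to the identity, which gives the bound on $F_{\overline W}$. Also $\operatorname{div}(\mathcal A\nabla w)=0$. By the Harnack inequality, $w/w(x_n)$ subconverges smoothly to a positive harmonic function on $\widetilde{\C^*}$. This surface is conformally $\C$, so the limit is $1$. Hence $\nabla F/w(x_n)\to0$ smoothly.

For both types, the gradient of $\log F$ in $(\theta,s)$ is therefore $o(1)$. This gives the last claim.
\end{proof}

\subsection{The shape of a sheet}
For points $x_n$ of type II, let $\ell_n$ be the affine function tangent to $u_n$ at $x_n$ in the rescaled picture.

\begin{lemma}\label{Asymptotic}
Let $x_n$ be of type II with $s\le L/8$, and put $\tau_n=|F(x_n)|/\rho(x_n)$. Then $\tau_n\to0$, and $v_n=(u_n-\ell_n)/\tau_n$ subconverges smoothly on $\widetilde{\C^*}$ to
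\begin{equation}\label{Model}
v=\re\Big(\frac{\hat F}{2\pi i}\log W\Big)+\text{an affine function},\qquad\hat F=\lim\frac{F(x_n)}{\tau_n\,\rho(x_n)}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove a more general statement. Suppose that $x_n$ is of type II, that $\tau_n\to0$ is any sequence with $\tau_n\rho(x_n)\ge|F(x_n)|$, and that
\begin{equation}\label{Growth}
\limsup_{n}|W|^2|\nabla^2v_n|\le C\max(1,|W|^{3/2})
\end{equation}
locally uniformly on an open sector of $\widetilde{\C^*}$ of infinite angle. We claim that \eqref{Model} holds for a subsequence.

By Lemma \ref{Separation}, the difference between the values of $v_n$ on successive turns converges smoothly to the constant $\re\hat F$. So \eqref{Growth} holds on all of $\widetilde{\C^*}$. The $v_n$ solve linear elliptic equations with coefficients tending smoothly to those of the Laplacian. Hence they subconverge smoothly to a harmonic function $v$ with single-valued gradient.

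Now $v_{WW}$ is holomorphic on $\C\setminus\{0\}$, and \eqref{Growth} forces $W^2v_{WW}=c_0+c_1W$. Since $v_W$ is single-valued, $c_1=0$. The form $\omega$ of the affine function $\ell_n$ has zero period. Subtracting it from that of $u_n$ and dividing by $\tau_n$, we find that $2v_W\,dW$ has period $\hat F$. This proves \eqref{Model}.

Next we show that
\begin{equation}\label{Hessian}
\rho^2|\nabla^2u|\le CE,\qquad E=|F|+\rho\,e^{s/2-L/4},
\end{equation}
on the rectangle $|\theta|\le(M+1)L$, $0\le s\le L/2$. Suppose instead that the maximum of $\rho^2|\nabla^2u|/E$ tends to infinity, and let it be attained at $x_n$. The ratio is bounded at points of type I, so $s\to\infty$. By (2) we have $\rho|\nabla^2u|\to0$ at $x_n$, so also $L/2-s\to\infty$.

Take $\tau_n=(\rho|\nabla^2u|)(x_n)$. By \eqref{Conf}, the rectangle covers a sector of infinite angle in the limit of the rescaled pictures. By Lemma \ref{Separation}, $E/E(x_n)\le(1+o(1))\max(1,|W|^{3/2})$ there. Maximality now gives \eqref{Growth}. Moreover $\hat F=0$, so $v$ is affine. This contradicts $|\nabla^2v_n|=1$ at $x_n$, and proves \eqref{Hessian}.

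Finally, if $s\le L/8$, then $\rho\,e^{s/2-L/4}\le\lambda_0e^{-L/16+o(L)}=o(|F|)$. For the points in the lemma, \eqref{Hessian} therefore gives \eqref{Growth} with $\tau_n=|F(x_n)|/\rho(x_n)$. This tends to $0$ because $u_n\to0$ smoothly.
\end{proof}

\subsection{A holomorphic pitch}
Let $g$ be the stereographically projected Gauss map, and let $\mathcal Q$ be the Hopf differential, normalized by $A=\re\mathcal Q$. Where $\mathcal Q\neq0$, choose a holomorphic coordinate $\chi$ in which $\mathcal Q$ is a constant multiple of $d\chi^2$. Set
\[
\mathcal S=\{g,\chi\}\,d\chi^2,\qquad P=\frac{i\mathcal Q}{2\mathcal S},
\]
where the braces denote the Schwarzian derivative. The holomorphic quadratic differential $\mathcal S$ does not depend on the choice of $\chi$; up to normalization it is the entropy differential of \cite{BM}. The function $P$ is holomorphic where $\mathcal S\ne0$. Reversing the orientation replaces $P$ by $\overline P$.

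On the helicoid $\lambda(e^{i\theta}\sinh\tau,\theta)$, with $\chi=\tau+i\theta$, we have $\mathcal Q=i\lambda\,d\chi^2$ and $g=-ie^\chi$. So $\mathcal S=-\frac12d\chi^2$ and $P=\lambda$.

In the setting of Lemma \ref{Asymptotic}, the rescaled metrics converge smoothly to $|dW|^2$, and
\[
\frac{\mathcal Q}{\tau_n}\to\frac{i\hat F}{2\pi}\,\frac{dW^2}{W^2}.
\]
Since $1/g=-2u_W/(1+\sqrt{1+|\nabla u|^2})$, suitable complex affine functions of $1/g$ converge smoothly to $1/W$. The Schwarzian is unchanged by M\"obius transformations of $g$. Hence $\mathcal S\to-\frac12dW^2/W^2$, and $P=(1+o(1))F/2\pi$ at $x_n$ in the original scale.

Let $\mathcal R$ be the union of the core $\{\rho\le\lambda(z),\ |\theta|\le ML\}$ of $\Sigma$ with the parts of both sheets where $|\theta|\le ML$ and $s\le L/8$. We have shown that $\mathcal Q$ and $\mathcal S$ have no zeros on $\mathcal R$, and that
\begin{equation}\label{PF}
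P=(1+o(1))\lambda\ \text{ on the core},\qquad P=(1+o(1))F/2\pi\ \text{ on the sheets}.
\end{equation}
In particular $|\arg P|<3\pi/4$ on $\mathcal R$.

The flat metric $|\mathcal S|$ is uniformly comparable to $ds^2+d\theta^2$ on the sheets, and to $\lambda^{-2}$ times the induced metric on the core. So a point of a sheet with $|\theta|\le(M-1)L$ and $s\le L/16$ is at distance at least $L/C$ from $\partial\mathcal R$. The exponential map at this point is a conformal local isometry from a Euclidean disk of radius $L/C$ into $\mathcal R$. The gradient estimate for the bounded harmonic function $\arg P$ then gives $|d\log P|\le C/L$ at the point. Integrating, and using \eqref{PF} and Lemma \ref{Separation}, we obtain
\begin{equation}\label{Boundary}
\Big|\log\frac{F(\theta,s)}{2\pi\lambda(\theta')}\Big|\le C\,\frac{|\theta-\theta'|+s}{L}+o(1)
\end{equation}
for $|\theta|,|\theta'|\le(M-1)L$ and $0\le s\le L/16$.

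\subsection{The limit}
The number $M$ was arbitrary. By \eqref{Boundary} with $s=0$, the functions $t\mapsto\lambda(\theta)/\lambda_0$, where $\theta=Lt$, subconverge locally uniformly on $\R$ to a positive continuous function $\Lambda_0$. On one of the sheets, define
\[
\Lambda_n(t+iy)=\frac{\overline{F(Lt,Ly)}}{2\pi\lambda_0},\qquad0<y<1.
\]
By Lemma \ref{Separation} and \eqref{Conf}, these maps have positive real part, and on each compact set they are quasiregular with dilatation tending to $1$. Bounded quasiregular maps of bounded dilatation form a normal family, and the dilatation is lower semicontinuous \cite{R}. So $(\Lambda_n-1)/(\Lambda_n+1)$ subconverges locally uniformly to a holomorphic function.

By \eqref{Boundary}, the corresponding limit $\Lambda$ of the $\Lambda_n$ is finite, and it extends continuously to $y=0$ with boundary values $\Lambda_0$. Hence $\re\Lambda>0$, and Schwarz reflection extends $\Lambda$ to an element of $\mathcal P$. Finally, $\log(1/\lambda)=(1+o(1))L$ for $|\theta|\le ML$. Therefore $\int_{z_n}^zdz/\mu=(1+o(1))\theta/L$ and $\mu/\mu(z_n)=(1+o(1))\lambda/\lambda_0$. This proves (3). \qed

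\section{Proof of Theorems \ref{Main} and \ref{Lower} and their corollaries}

\begin{proof}[Proof of Theorem \ref{Main}(1)]
Let $\mu$ be the admissible function and $\sigma(\xi)$ the corresponding holomorphic solution. Fix $b<1$ close to $1$, and then $\eta$ small in terms of $b$. Below, $o(1)$ refers to $\delta\to0$ with $b$ and $\eta$ fixed, and is uniform in all other data. Define
\[
c=G_\eta*(\gamma\circ\sigma),\qquad\zeta(\xi)=b^{-2}\int_0^\xi\log(1/\sigma')\,d\xi.
\]

Fix $t_0\in\R$, and put $\sigma_0=\sigma(t_0)$, $\mu_0=\sigma'(t_0)$ and $L=\log(1/\mu_0)$. By Lemma \ref{PLemma}, $|\sigma(t)-\sigma_0|\le\mu_0e^{2|t-t_0|}$ for real $t$. Since $|\ddot\gamma|\le\delta$, we get
\begin{equation}\label{Smooth}
c(\xi)=\gamma(\sigma_0)+\big((G_\eta*\sigma)(\xi)-\sigma_0\big)\dot\gamma(\sigma_0)+o(\mu_0^2)\qquad\text{for }|\xi-t_0|\le2.
\end{equation}
Let $v=(c_\xi\cdot c_\xi)^{1/2}$, positive on $\R$, and let $T=c_\xi/v$. Differentiating \eqref{Smooth} and using Lemma \ref{PLemma}, we find that on $|\xi-t_0|\le b$,
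\[
v=(1+O_b(\eta))\sigma',\qquad T=\dot\gamma(\sigma_0)+o(\mu_0),\qquad\zeta_\xi=b^{-2}L+O_b(1).
\]
For small $\eta$, both $|v|$ and $\re v$ are comparable to $\mu_0$ there, with constants depending on $b$.

Since $\re\zeta_\xi>0$ on the convex set $U_b$, the map $\zeta$ is injective there, and we use it as coordinate. Fix $b'\in(b^2,b)$. The image of the disk $|\xi-t_0|\le b'$ contains the disk of radius $(b'b^{-2}-o(1))L$ about $\theta_0=\zeta(t_0)$. Put $f=v/\zeta_\xi$. Complete $T$ to a frame by solving $n_j'=-(n_j\cdot T')T$, and put $k_j=n_j\cdot T'$. Then \eqref{Frame} holds. On the disk about $\theta_0$, Cauchy's estimates give
\[
C_b^{-1}\frac{\mu_0}{L}\le\re f\le|f|\le C_b\frac{\mu_0}{L},\qquad|f'|\le C_b\frac{\mu_0}{L^2},\qquad k=o\Big(\frac{\mu_0}{L}\Big).
\]
The equation $|f|\sinh s=2$ thus defines a continuous function $S$, with $S(\theta_0)=L+\log L+O_b(1)$. So $I_{\theta_0}$ lies in this disk. For small $\delta$, conditions (a)--(d) of Proposition \ref{Embed} hold, and we obtain a properly embedded disk $\Sigma$.

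Let $\tilde\sigma=(G_\eta*\sigma)(t_0)=\sigma_0+O(\eta\mu_0)$. As $t_0$ varies, $\tilde\sigma$ takes every real value. By \eqref{Smooth} and Lemma \ref{PLemma},
\[
c(\theta_0)=\gamma(\tilde\sigma)+o(\mu_0^2),\qquad T(\theta_0)=\dot\gamma(\tilde\sigma)+o(1),\qquad\frac{f(\theta_0)}{\lambda(\tilde\sigma)}=b^2+O(\eta)+o(1).
\]
Note that $\mu_0^2=o(f(\theta_0))$. Choose $b$ and $\eta$ so that the last ratio is close enough to $1$, in terms of $\epsilon$. The last part of Proposition \ref{Embed} then shows that $\Sigma$ is $\epsilon$-modeled on $(\gamma,\lambda)$ for small $\delta$. The curvature bound follows from \eqref{CurvBound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(2)]
Let $\Sigma_n$ be $\delta_n$-modeled on $(\gamma_n,\hat\lambda_n)$, where these data satisfy the hypotheses with $\delta_n\to0$. It suffices to verify the hypothesis of Lemma \ref{Local} for $\hat\lambda_n\log(1/\hat\lambda_n)$.

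Given base points, translate the parameter and apply rigid motions so that they are at $\sigma=0$, with $\gamma_n(0)=0$ and $\dot\gamma_n(0)=e_z$. Cut $\Sigma_n$ with a transverse sphere about $0$ of radius in $[\frac12,1)$, and keep the component containing the model helicoid at $0$. Proposition \ref{Profile} applies to it. No orthogonal map is needed, because this model is a vertical right-handed blowup.

For $\sigma$ tending to $0$, the models at the points $\gamma_n(\sigma)$ overlap in a chain, so they lie in the same component. They are almost vertical. So $\Gamma_n$ passes within $o(\hat\lambda_n(\sigma))$ of $\gamma_n(\sigma)$, and
\[
\hat\lambda_n(\sigma)=(1+o(1))\lambda_n(z(\sigma)),
\]
where $z(\sigma)$ is the height of $\gamma_n(\sigma)$. Since $dz/d\sigma=1+o(1)$, Proposition \ref{Profile}(3) gives the required convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lower}]
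Suppose the theorem fails for a sequence with $\lambda_0\le r\to0$, and apply Proposition \ref{Profile} with $x_n=0$. We claim that at the origin
\[
\lambda(0)\le(1+o(1))\lambda_0,\qquad\rho\le(\tfrac12+o(1))\lambda_0.
\]
If $\rho/\lambda(0)$ is bounded, this follows from the formula for $|A|$ on $\Hel$. If $\rho/\lambda(0)\to\infty$, then $\rho=o(\lambda_0)$ by Proposition \ref{Profile}(2). So the claim holds, and $\Gamma$ meets $\partial B_r$ at some height $z_*\in(0,r]$.

An element of $\mathcal P$ with $\Lambda(0)=1$ satisfies $|\Lambda'|\le\frac\pi2\Lambda$ on $\R$, and hence $\int_0^\infty\Lambda\ge2/\pi>1/2$. Proposition \ref{Profile}(3) therefore gives, uniformly for $z\in[0,r]$,
\[
\mu(z')\le\mu(z)+\tfrac\pi2(z'-z)+o(\mu(z))\qquad\text{when }0\le z'-z\le\mu(z)/2.
\]
Go from $0$ to $z_*$ in steps of length $\mu(z)/2$, followed by one shorter step. The errors in the full steps sum to $o(r)$. We obtain $\mu(z_*)\le(1+o(1))m$, and so $\lambda(z_*)\le(1+o(1))m/\log(1/m)$. This is a contradiction.
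\end{proof}

For the corollaries, observe that the disks of Theorem \ref{Main}(1) satisfy
\begin{equation}\label{Slice}
\lambda(\sigma)\sup_{\Sigma\cap D_\sigma}|A|=\sqrt2+O(\epsilon).
\end{equation}
Indeed, the helicoidal model applies within distance $\lambda(\sigma)/\epsilon$ of $\gamma(\sigma)$, and the bound $|A|\dist(\cdot,\gamma)\le C$ applies beyond that distance.

\begin{proof}[Proof of Corollaries \ref{Lip}, \ref{Sets} and \ref{Slowest}]
In Corollary \ref{Lip}(1), the function $\mu=\lambda\log(1/\lambda)$ satisfies $|d\log\mu/dt|=|\dot\mu|\le\delta$. As $\delta\to0$, all the limits in Lemma \ref{Local} equal $1$, so Theorem \ref{Main}(1) applies. The Lipschitz bound in Corollary \ref{Lip}(2) follows from Theorem \ref{Main}(2) and Lemma \ref{PLemma}.

For Corollary \ref{Sets}, fix a small $\epsilon$. Define $\lambda_j<1/e$ by $\lambda_j\log(1/\lambda_j)=\beta(m+1/j)$, where $\beta$ is small in terms of the Lipschitz constant of $m$. Corollary \ref{Lip}(1) gives disks $\Sigma_j$. By \eqref{Slice} and the bound on $|A|\dist(\cdot,\gamma)$, their curvature blows up exactly on $\gamma(m^{-1}(0))$. Elsewhere a subsequence converges to a lamination, and \eqref{Slice} passes to the limit.

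For the lower bound in Corollary \ref{Slowest}, choose $x_n\to0$ with $|A|(x_n)\to\infty$. Apply Theorem \ref{Lower}, after a dilation, to the component through $x_n$ in a ball about $x_n$ of essentially fixed radius. Let $n\to\infty$ with $r$ fixed. The dilation changes $\log(1/r)$ only by a bounded amount.

It remains to prove optimality. For small $\beta>0$, define
\[
\sigma_j'(t)=\beta\sum_{l\in\mathbb Z}\sech\frac{\pi(t-lj)}{2},\qquad\sigma_j(0)=\beta.
\]
The corresponding functions $\mu_j$ are admissible and have period $2\beta$. As $j\to\infty$ they converge uniformly to $\beta|\sin(\pi\sigma/2\beta)|$, which vanishes at $0$ and has slope $\pm\pi/2$ there. Given $\epsilon$, Theorem \ref{Main}(1) realizes all of them along the $z$-axis, for $\beta$ small. This shows that the constant in Corollary \ref{Lip}(2) is optimal.

The blowup set of these disks is $\{(0,0,z):z\in2\beta\mathbb Z\}$. Consider a point of $\mathcal L\cap\partial B_r$. If it is at distance at least $\epsilon r$ from the axis, then $|A|\le C/(\epsilon r)$. Otherwise $|z|\ge(1-\epsilon)r$, and \eqref{Slice} gives
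\[
|A|\le\Big(\frac{2\sqrt2}{\pi}+O(\epsilon)\Big)\frac{\log(1/r)}{r}
\]
for small $r$. So the constant in Corollary \ref{Slowest} is optimal too.
\end{proof}

\section{Proof of Theorem \ref{NotC11}}

The blowup set will contain line segments separated by gaps. Across the $j$th gap, whose length is $O(\delta_j)$, the axis will be displaced sideways by much more than $\delta_j^2$.

\subsection{A single gap}
For $0<\eta\le1/4$ and a small absolute constant $\epsilon_1>0$, set
\[
\phi_\eta(\xi)=\sech\frac{\pi(1-\eta)\xi}{2},\qquad\kappa_\eta(\xi)=\epsilon_1G_\eta(\xi-i).
\]
Recall that $\re\sech(x+iy)=\cosh x\cos y/(\sinh^2x+\cos^2y)$. Where $|\im\xi-1|\le\eta/2$, the relevant cosine is comparable to $\eta$. There, with $t=\re\xi$, we get $\re\phi_\eta\ge e^{-t^2/\eta^2}/(C\eta)$. Hence
\begin{equation}\label{Bump}
\begin{aligned}
|\phi_\eta|+|\phi_\eta'|+|\kappa_\eta|&\le C_\eta\re\phi_\eta&&\text{on }U_{1+\eta/2},\\
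|\kappa_\eta|&\le C\epsilon_1\re\phi_\eta&&\text{where }|\im\xi-1|\le\eta/2,
\end{aligned}
\end{equation}
with $C$ absolute.

Given functions $\mu(\xi)$ and $\kappa(\xi)$, define data for Proposition \ref{Embed} by
\begin{equation}\label{Data}
d\zeta=\log(1/\mu)\,d\xi,\qquad f\,d\zeta=\mu\,d\xi,\qquad k\,d\zeta=\kappa\,d\xi.
\end{equation}
For real $\xi=t$, the system \eqref{Frame} gives $dc/dt=\mu T$ and $dT/dt=\re(\bar\kappa N)$.

\begin{lemma}\label{OneBump}
There is $\delta(\eta)>0$ with the following property. Let $0<\beta\le\delta\le\delta(\eta)$ and $t_0\in\R$. Let $\mu$ and $\kappa$ be holomorphic on $|\xi-t_0|\le1+\eta/2$, with $\mu$ real on $\R$. Suppose they are within $\beta^2$, in $C^1$, of $\beta+\delta\phi_\eta$ and $\delta\kappa_\eta$ respectively. Then (c) defines $S(\theta_0)$ at $\theta_0=\zeta(t_0)$, and (a) and (b) hold on $I_{\theta_0}$.
\end{lemma}

\begin{proof}
Let $\mu_0=\mu(t_0)$ and $L=\log(1/\mu_0)$, and let $o(1)$ refer to $\delta\to0$ with $\eta$ fixed. By \eqref{Bump}, both $|\mu|$ and $\re\mu$ are comparable to $\mu_0$ on the disk, and $|\mu'|+|\kappa|\le C_\eta\mu_0$. So $\zeta_\xi=L+O_\eta(1)$, and $\zeta$ can be inverted on $|\zeta-\theta_0|\le(1+\eta/4)L$. There
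\[
\re f=(1+o(1))\frac{\re\mu}{L},\qquad|k|=(1+o(1))\frac{|\kappa|}{L},\qquad|f|+L|f'|\le C_\eta\frac{\mu_0}{L}.
\]
Thus $S(\theta_0)=(1+o(1))L$, and $\xi=t_0+is/L+o(1)$ on $I_{\theta_0}$. Condition (b) and the first two parts of (a) follow.

Where $\im\xi<1-\eta/2$, we have $|f|e^s=o(1)$ and $|k|\le C_\eta\re f$. Elsewhere on $I_{\theta_0}$, we have $|f|e^s\le5$, and $|k|\le C\epsilon_1\re f$ by \eqref{Bump}. So the last part of (a) holds if $\epsilon_1$ is small enough in terms of $\epsilon_0$.
\end{proof}

\begin{lemma}\label{Offset}
Let $c(t)$, $t\in\R$, be the arc defined by $\mu=\delta\phi_\eta$ and $\kappa=\delta\kappa_\eta$. It has length at most $3\delta$. If $\delta$ is small in terms of $\eta$, its final point is at distance at least $C^{-1}\epsilon_1\delta^2\log(1/\eta)$ from its initial tangent line, with $C$ absolute.
\end{lemma}

\begin{proof}
The length is $2\delta/(1-\eta)$. The frame varies by $O_\eta(\delta)$, so
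\[
T(t)\cdot N(-\infty)=\delta\int_{-\infty}^t\kappa_\eta+O_\eta(\delta^2).
\]
Let $H(\xi)=\int_\xi^{\infty}\phi_\eta$, which is holomorphic and bounded on $U_1$. Fubini's theorem and a shift of the contour give
\begin{align*}
\big(c(\infty)-c(-\infty)\big)\cdot N(-\infty)&=\delta^2\int_\R\kappa_\eta H\,dt+O_\eta(\delta^3)\\
&=\epsilon_1\delta^2\int_\R G_\eta(t)H(t+i)\,dt+O_\eta(\delta^3).
\end{align*}
Now $-\im H(t+i)=\int_0^1\re\phi_\eta(t+iy)\,dy$ is positive for all $t$. For $|t|\le\eta$ the integrand is at least $1/(C(1-y+\eta))$, so the integral is at least $C^{-1}\log(1/\eta)$. The modulus of the left side above is the distance in question, and the lemma follows.
\end{proof}

\subsection{Infinitely many gaps}
Choose $\eta_j\to0$, and then $\delta_j$ small enough for Lemmas \ref{OneBump} and \ref{Offset} with $\eta=\eta_j$. We also make $\sum_j\delta_j(1+\int_\R|\kappa_{\eta_j}|)$ as small as we wish. For $n\in\mathbb N$ and $\beta>0$, put $t_j=(\delta_1+\dots+\delta_{j-1})/\beta$ and
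\[
\mu=\beta+\sum_{j\le n}\delta_j\phi_{\eta_j}(\xi-t_j),\qquad\kappa=\sum_{j\le n}\delta_j\kappa_{\eta_j}(\xi-t_j).
\]

Fix $n$ and let $\beta$ be small. On the disk of radius $2$ about any real $t_0$, the terms of these sums, other than the one with $t_j$ nearest to $t_0$, are exponentially small in $1/\beta$. So Lemma \ref{OneBump} applies at every $t_0$, after a translation of $\xi$. The local inverses of $\zeta$ agree on overlaps, because they agree on $\R$. Thus \eqref{Data} defines data on a domain $\Omega$ which satisfy (a)--(c).

Normalize so that $c=0$ and the frame is standard at $t=0$. The curve $c$ has infinite length in both directions and very small total curvature. So it is a graph of very small slope over the $z$-axis. Mollifying this graph at unit scale gives a curve $\gamma$ of reach at least $10$ for which (d) holds and $B_{1/2}\subset\Tube_\gamma$. Let $\Sigma_{n,\beta}$ be the component through $0$ of the intersection of $B_{1/2}$ with the disk given by Proposition \ref{Embed}. It is a minimal disk properly embedded in $B_{1/2}$.

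As $\beta\to0$, the curve $c$ converges to a $C^1$ curve made of two rays and arcs $c_1,\dots,c_n$ joined by segments. The arc $c_j$ is congruent to the arc of Lemma \ref{Offset} with parameters $(\eta_j,\delta_j)$. The segment from $c_j$ to $c_{j+1}$ has length $\beta(t_{j+1}-t_j)=\delta_j$. These pieces do not depend on $n$.

Along $c$, the normal of $\Sigma_{n,\beta}$ turns at least at unit speed with respect to $\theta$. Hence $|A|\ge1/f\ge1/\mu$ there. At points of $c$ converging to the interior of a segment, $\mu\to0$. So we may choose $\beta_n\to0$ such that the curvature of $\Sigma_{n,\beta_n}$ blows up on all the segments. Pass to a subsequence with a blowup set $K$. This set is closed, so it contains the initial point $p_j$ and the final point $q_j$ of $c_j$ for $j\ge2$. It also contains $p=\lim p_j\in B_{1/2}$.

Suppose a neighborhood of $p$ in $K$ lay in the graph of a $C^{1,1}$ function. For large $j$, this graph would contain $q_j$ and the segment ending at $p_j$. Its tangent line at $p_j$ would then be the initial tangent line of $c_j$. So $q_j$ would lie within $C|q_j-p_j|^2\le9C\delta_j^2$ of that line, with $C$ independent of $j$. Since $\eta_j\to0$, this contradicts Lemma \ref{Offset}. \qed

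\begin{thebibliography}{MPR}

\bibitem[BB1]{BB1} J. Bernstein and C. Breiner, \emph{Helicoid-like minimal disks and uniqueness}, J. Reine Angew. Math. 655 (2011), 129--146.

\bibitem[BB2]{BB2} J. Bernstein and C. Breiner, \emph{Distortions of the helicoid}, arXiv:0805.4775.

\bibitem[BM]{BM} J. Bernstein and T. Mettler, \emph{Characterizing classical minimal surfaces via the entropy differential}, arXiv:1301.1663.

\bibitem[BK1]{BK1} C. Breiner and S. J. Kleene, \emph{A minimal lamination of the interior of a positive cone with quadratic curvature blowup}, arXiv:1311.7102.

\bibitem[BK2]{BK2} C. Breiner and S. J. Kleene, \emph{Logarithmically spiraling helicoids}, arXiv:1404.6996.

\bibitem[CM1]{CM1} T. H. Colding and W. P. Minicozzi II, \emph{Minimal annuli with and without slits}, J. Symplectic Geom. 1 (2001), 47--61.

\bibitem[CM2]{CM2} T. H. Colding and W. P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold. II. Multi-valued graphs in disks}, Ann. of Math. (2) 160 (2004), 69--92.

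\bibitem[CM3]{CM3} T. H. Colding and W. P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a 3-manifold. IV. Locally simply connected}, Ann. of Math. (2) 160 (2004), 573--615.

\bibitem[CM4]{CM4} T. H. Colding and W. P. Minicozzi II, \emph{Embedded minimal disks: proper versus nonproper---global versus local}, Trans. Amer. Math. Soc. 356 (2004), 283--289.

\bibitem[D]{D} B. Dean, \emph{Embedded minimal disks with prescribed curvature blowup}, Proc. Amer. Math. Soc. 134 (2006), 1197--1204.

\bibitem[HW]{HW} D. Hoffman and B. White, \emph{Sequences of embedded minimal disks whose curvatures blow up on a prescribed subset of a line}, Comm. Anal. Geom. 19 (2011), 487--502.

\bibitem[Kh]{Kh} S. Khan, \emph{A minimal lamination of the unit ball with singularities along a line segment}, Illinois J. Math. 53 (2009), 833--855.

\bibitem[K1]{K1} S. J. Kleene, \emph{A minimal lamination with Cantor set-like singularities}, Proc. Amer. Math. Soc. 140 (2012), 1423--1436.

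\bibitem[K2]{K2} S. J. Kleene, \emph{Minimal laminations with prescribed convex curvature blowup}, arXiv:1410.3183.

\bibitem[M]{M} W. H. Meeks III, \emph{Regularity of the singular set in the Colding--Minicozzi lamination theorem}, Duke Math. J. 123 (2004), 329--334.

\bibitem[MPR]{MPR} W. H. Meeks III, J. P\'erez and A. Ros, \emph{Local removable singularity theorems for minimal laminations}, J. Differential Geom. 103 (2016), 319--362.

\bibitem[MR]{MR} W. H. Meeks III and H. Rosenberg, \emph{The uniqueness of the helicoid}, Ann. of Math. (2) 161 (2005), 727--758.

\bibitem[MW]{MW} W. H. Meeks III and M. Weber, \emph{Bending the helicoid}, Math. Ann. 339 (2007), 783--798.

\bibitem[R]{R} S. Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem[W]{W} B. White, \emph{Curvatures of embedded minimal disks blow up on subsets of $C^1$ curves}, arXiv:1103.5551.

\end{thebibliography}

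\end{document}
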